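\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{{\bf 1}}
\newcommand{\m}{{\bf m}}
\DeclareMathOperator{\SLE}{SLE}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\capa}{cap}
\newtheorem{thm}{Theorem}
\newtheorem{Prop}[thm]{Proposition}
\newtheorem{Lem}[thm]{Lemma}
\newtheorem{Cor}[thm]{Corollary}

\title{Commuting SLEs, self-avoiding loops and Painlev\'e III}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $\SLE_{8/3}$ loop measure describes the outer boundaries of Brownian loops and of percolation clusters, and conjecturally the scaling limit of critical self-avoiding polygons. To move away from the critical point, one weights each loop by an exponential of its natural length. Fendley and Saleur, and then Zamolodchikov, predicted that on a cylinder the resulting partition functions are given by a Painlev\'e III transcendent.

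We prove these predictions for the continuum measure. This gives the exact law of the length of a loop that winds around the cylinder. The main step compares the two planar pairings of four commuting SLEs near a point where the curves almost touch. It yields an identity between one-loop and two-loop expectations, and hence a closed system of quadratic differential equations.
\end{abstract}

\section{Introduction}

Many exact formulae for Schramm-Loewner Evolutions come from linear differential equations. In \cite{Dub}, Dub\'edat considered $2n$ boundary points joined by $n$ commuting SLEs, and wrote solutions of the associated holonomic system as Euler integrals. For $\kappa=8/3$, each planar pairing gives one solution, which is the mass of $n$ disjoint curves. This linear theory is now well understood; see \cite{FK,KP,FLPW} and the recent classification \cite{CHW}.

These results concern conformally covariant quantities, and so describe a model exactly at its critical point. For self-avoiding polygons, a small change of fugacity should weight the limiting loop by $e^{-t\ell}$, where $\ell$ is its natural length, that is, its $4/3$-dimensional Minkowski content \cite{LR,Zh}. To solve the near-critical model is then to compute the law of $\ell$. The massive SLEs that have been analysed exactly rest on free bosons or free fermions \cite{MS}, which are not available here. The natural length is known to have finite moments \cite{RZ}, and its lower tail is known up to constants in the exponent \cite{HY}. We know of no published exact law.

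There is however a precise prediction. Using the supersymmetry of polymers found by Saleur \cite{Sal} and the $tt^*$ equations of Cecotti and Vafa \cite{CV}, Fendley and Saleur \cite{FS} argued that a polymer ring around a cylinder is described by a solution of the radial sinh-Gordon equation, which is a form of Painlev\'e III:
\begin{equation}\label{P3}
U''+\frac1rU'=\frac12\sinh 2U,\qquad \lim_{r\to0}rU'(r)=-\frac13,\qquad \lim_{r\to\infty}rU'(r)=0.
\end{equation}
Zamolodchikov \cite{Zam} conjectured that the same function governs contractible rings, and related it to the thermodynamic Bethe ansatz. Tracy and Widom \cite{TW2} proved the latter relation, which is a statement about integral equations. The connection with random loops remained a prediction.

In this article we prove both predictions for Werner's $\SLE_{8/3}$ loop measure \cite{W}. Restricted to the non-contractible loops of a flat cylinder, and taken modulo translations, this measure is finite. Normalize it to a probability ${\bf P}$, and put ${\sf g}=\Gamma(1/3)/\Gamma(2/3)$. Theorem \ref{main} states that
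$${\bf E}\left[\exp\left(-\frac{9\,r^{4/3}}{4{\sf g}^2}\,\frac{\ell}{{\bf E}\ell}\right)\right]=-3rU'(r),\qquad r>0,$$
and that the partition function of rooted contractible loops is proportional to $r^{2/3}\cosh 2U(r)$. By \cite{W}, ${\bf P}$ is also the law of the outer boundary of a Brownian loop, or of a continuum percolation cluster, around the origin, read in logarithmic coordinates. We neither use nor prove the convergence of lattice self-avoiding polygons.

The proof starts from the two-curve systems of \cite{Dub}. Where two strands almost touch, their four ends can be joined in the other planar way. We show that moving one strand relative to the other has the same first-order effect for both pairings, provided the displacement is turned by a right angle. The reason is that the four ends, grown simultaneously, are driven by a Dyson Brownian motion \cite{Ca,HL}, and a cyclic relabelling shifts its centre of mass by exactly $\pi/2$. This resembles the phase cancellations behind parafermionic observables \cite{DCS}. It is local, so it survives the weight $e^{-t\ell}$. Since reconnection turns one loop into two, it produces quadratic equations.

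Section 2 collects background and a priori estimates. Section 3 proves the reconnection identity. Section 4 expands the loop measure near a point, to the order needed to use this identity for rooted loops. We derive two differential equations in Section 5 and solve them in Section 6.

\section{Background and notations}

Throughout, $\kappa=8/3$. We write $\m[F]$ for the integral of $F$ against a measure $\m$, and $|\m|$ for the total mass. The constants $c,C$ may change from line to line.

\subsection{Loop measures}

Werner's measure $\nu$ on simple loops is defined on every Riemann surface \cite{W}. A conformal map from $O$ onto $O'$ sends the restriction of $\nu$ to loops in $O$ to its restriction to loops in $O'$. We denote by $\nu^{(2)}$ the restriction of $\nu\otimes\nu$ to disjoint pairs. A \emph{configuration} $\Sigma$ is one loop or the union of two disjoint loops.

We use the following facts from \cite{Zh}. Almost every loop $\gamma$ carries a Minkowski content measure $L_\gamma$, which charges every arc and transforms with the factor $|f'|^{4/3}$ under a conformal map $f$. One has
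$$\nu(d\gamma)L_\gamma(dz)=\nu_z(d\gamma)\,d^2z,$$
where the rooted measures $\nu_z$ are conformally covariant with weight $2/3$. In the plane,
$$\nu_z[\diam\gamma>r]=cr^{-2/3},\qquad \nu_z[L_\gamma(dw)]=c_*|w-z|^{-4/3}d^2w.$$
If the loop is explored from its root in both directions up to positive stopping times, the rest is a chordal SLE.

A \emph{chord} of a disc $B$ is the closure of a component of $\gamma\cap B$, for a loop $\gamma\not\subset B$. Choosing a root on the chord according to normalized length gives the following property.
\begin{itemize}
\item[(M)] Under $\nu$ with a marked chord of $B$, the rest of the loop is a chordal SLE in the complement of the chord.
\end{itemize}

Let ${\mc C}=\C/2\pi i\Z$, with coordinate $\xi$. We identify it with $\C\setminus\{0\}$ by $w=e^\xi$, and $\nu_1$ always denotes the measure rooted at $w=1$. The length of a loop on the cylinder is $\ell=\int|w|^{-4/3}L_\gamma(dw)$. Let ${\mc N}$ be the set of non-contractible loops. On ${\mc N}$, the measure $\nu$ is the product of $\lambda\,dx$, for the horizontal position, and a probability ${\bf P}$ on shapes, where $0<\lambda<\infty$. Define
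$$Z(t)={\bf E}[e^{-t\ell}],\qquad N(t)=\nu_1[\ind_{\mc N}e^{-t\ell}],\qquad T(t)=\nu_1[1-\ind_{{\mc N}^c}e^{-t\ell}].$$
Thus $-T$ is the partition function of rooted contractible loops, with the infinite mass of small loops subtracted. The two-point formula gives $\nu_1[\ell]<\infty$, so these functions are $C^1$ on $[0,\infty)$. From the definitions,
\begin{equation}\label{NZ}
N=-\frac{\lambda}{2\pi}Z',\qquad 0<N(0)=T(0)<\infty.
\end{equation}

\subsection{Commuting SLEs}

For a simply connected domain $D$ with prime ends $a,b$, let $\mu_D(a,b)$ be the law of chordal SLE, multiplied by the $5/8$-th power of the boundary Poisson kernel. It is a $5/8$-density at $a$ and $b$; the choice of local coordinates will always cancel. By conformal restriction \cite{LSW}, these measures are consistent under inclusion of domains, and so they extend to multiply connected domains \cite{Law}. The Markov property has the following form \cite{LSW,Law}. Given an initial piece $\eta$, stopped at a stopping time, the rest has law proportional to $\mu_{D\setminus\eta}({\rm tip},b)$, and
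\begin{equation}\label{prop}
\frac{\mu_D(a,b)(d\eta)}{|\mu_{D\setminus\eta}({\rm tip},b)|}\quad\text{depends neither on $b$ nor on the part of $D$ away from $\eta$.}
\end{equation}

Let $n\in\{2,4\}$ and $\theta_1<\dots<\theta_n<\theta_1+2\pi$. For a planar pairing $\alpha$ of the points $e^{i\theta_j}$, let $\mu^\alpha_\theta$ be the product of the chordal measures in the unit disc $\U$, restricted to disjoint curves. Its mass is an explicit solution of the system of \cite{Dub} (see Sections 3.4 and 4.1 there). Grow the $n$ ends simultaneously, each at rate $1/n$ in radial capacity, until the time $\sigma$ at which a curve is completed; for this parameterization see \cite{HL,HWY}. Put
$$\Delta(\theta)=\prod_{j<k}|e^{i\theta_j}-e^{i\theta_k}|^{3/4},\qquad x_n=\frac{9n^2-4}{48},$$
so that $x_2=2/3$, $x_4=35/12$ and $x_6=20/3$. If $F$ is a function of the unexplored curves at time $s$, mapped back to $\U$, then
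\begin{equation}\label{girs}
\mu^\alpha_\theta[F;\sigma>s]=e^{-x_ns}\Delta(\theta)\,\E_\theta\big[\Delta(\theta(s))^{-1}\mu^\alpha_{\theta(s)}[F]\big],
\end{equation}
where $\E_\theta$ refers to the non-colliding Dyson process
$$d\theta_j=\sqrt{\kappa/n}\,dB_j+\frac2n\sum_{k\ne j}\cot\frac{\theta_j-\theta_k}2\,ds.$$
Indeed $|\mu^\alpha_\theta|$ and $\Delta$ are eigenfunctions of the operators
$$\frac\kappa2\partial_j^2+\sum_{k\neq j}\Big(\cot\frac{\theta_k-\theta_j}2\,\partial_k-\frac{5}{16}\sin^{-2}\frac{\theta_k-\theta_j}2\Big),$$
with eigenvalues $5/48$ and $3(1-n^2)/16$. So $e^{x_ns}\Delta/|\mu^\alpha|$ is a local martingale, and (\ref{girs}) is Girsanov's theorem. The Dyson process does not depend on $\alpha$.

Let $\bar\theta$ be the mean of the $\theta_j$. For $n=2$, put $\Theta=(\theta_2-\theta_1)/2$, and let $P_s$ be the semigroup of $(e^{i\theta_1},e^{i\theta_2})$ under chordal SLE, killed at $\sigma$.

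\begin{Lem}\label{mix}
(i) For the Dyson process, $\bar\theta$ is a Brownian motion of variance $\kappa s/n^2$, independent of $\theta-\bar\theta$. The latter has an invariant probability $\varpi\propto\Delta^4$, and its transition density with respect to $\varpi$ is $1+O(e^{-s})$, uniformly for $s\ge2$.

(ii) As operators on bounded functions,
$$P_s=\sum_{p=-1}^1e^{-(2+|p|)s/3}\,\Pi_p+O(e^{-2s}),$$
where $\Pi_p$ is the rank one spectral projection onto $G_p=e^{ip\bar\theta}\sin^2\Theta$.
\end{Lem}

\begin{proof}
The drifts sum to zero and depend only on differences, which gives the independence. They form a gradient, and $\theta-\bar\theta$ is reversible for $\varpi$. Since $\frac{d}{dx}\cot(x/2)\le-1/2$, two copies of $\theta-\bar\theta$ driven by the same noise approach each other at least at rate $e^{-s}$. Hence the spectral gap is at least $1$.

Adding a bounded drift to one copy makes them meet by time $1$. Girsanov's theorem then gives Wang's inequality $(\E_\theta F)^2\le C\,\E_{\theta'}F^2$ for functions $F$ of $\theta-\bar\theta$ at time $1$ \cite{Wang}. Integrating in $\theta'$ shows that the time one operator maps $L^2(\varpi)$ to $L^\infty$, and by duality $L^1$ to $L^2$. This proves (i).

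For $n=2$, (\ref{girs}) reads $P_sF=e^{-2s/3}\sin^2\Theta\;\E_\theta[(F\sin^{-2}\Theta)(\theta(s))]$, and $\sin^{-2}\Theta\in L^1(\varpi)$. The function $e^{ip\bar\theta}$ decays at rate $p^2/3$. The generator of $\Theta$ is $\frac13\partial^2+\cot\Theta\,\partial$, whose Gegenbauer eigenfunctions decay at rates $k(k+3)/3$. Apart from $k=0$, $|p|\le1$, all total rates are at least $4/3$. This proves (ii).
\end{proof}

\subsection{Crossing estimates}

A \emph{strand} of a configuration in an annulus is an arc that stays in the annulus and joins its two boundary circles. The next proof follows the description of percolation perimeters in \cite{ADA}.

\begin{Lem}\label{arms}
Let $\m$ be $\nu$ or $\nu^{(2)}$, restricted to configurations in which each loop meets a given disc $B(z,r)$ and has diameter at least $r/10$.

(i) Let $A_1,\dots,A_n$ be disjoint annuli, disjoint from $B(z,2r)$, with radii $r_j<R_j$, and let $k_j\in\{2,4,6\}$. The $\m$-mass of configurations with at least $k_j$ strands in each $A_j$ is at most $C_n\prod_j(r_j/R_j)^{x_{k_j}}$.

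(ii) The $\nu$-mass of loops with at least $k\ge1$ strands in an annulus of ratio $2$ is at most $Ce^{-ck}$.

(iii) For one loop, $\m[L_\gamma(B(z,r))^n]\le C_nr^{4n/3}$.

(iv) The loops of ${\mc C}$ that meet $\{|\Re\xi|\le1\}$ and contain an arc whose lift to $\C$ has diameter at least $R\ge1$ have mass at most $Ce^{-c\sqrt R}$.
\end{Lem}

\begin{proof}
Consider the full-plane scaling limit of the interface loops of critical site percolation on the triangular lattice \cite{CN}. It is M\"obius invariant \cite{GMQ}. Call a \emph{hull} the complement, in the sphere, of a complementary component of one of these loops. By \cite{W}, the boundaries of the hulls that avoid $\infty$ have intensity $c\nu$, and so the same holds with any point in place of $\infty$. Two disjoint simple loops bound two disjoint closed discs of the sphere, and percolation is independent in disjoint regions. Hence pairs of disjoint hulls have intensity $c^2\nu^{(2)}$.

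Fix a point outside a hull. Say that the approximating lattice interface is black on the side of this point, and has a white cluster $W$ on its other side. Take the black circuit closest to $W$ that separates $W$ from the point. Its sites lie along the interface, and no black path cuts across the disc that it bounds on the side of $W$.

Suppose that one such circuit, or two with disjoint discs, have $k$ strands in an annulus. Consider a sector between consecutive strands that lies on the disc side of one of them. It contains a crossing of the opposite colour, since otherwise a path of the same colour would cut across the disc. There are at least $k/2$ such sectors, so there are $3k/2$ disjoint arms, not all of one colour. For small mesh, this has probability at most a constant times the ratio of the radii to the power $((3k/2)^2-1)/12=x_k$; see \cite{SW,No}, and \cite{DGLZ} for the estimate up to constants.

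The circuits are tight as curves \cite{AB}, and their limits are simple because $x_4>2$. A limit lies on the continuum interface and separates it from the chosen point, so it is the boundary of the hull.

Each oriented edge belongs to a bounded number of these circuits. By Menger's theorem, their total number of strands in an annulus of ratio $2$ is at most a constant times the number of disjoint monochromatic crossings. That number has exponential tails by the RSW and BK inequalities, which gives (ii). It also bounds the number of hulls counted by $\m$ by a variable that has all moments and depends only on percolation in $B(z,2r)$. Independence and Fatou's lemma give (i).

For (iii), take $r=1$. Given $z_1,\dots,z_n$ in the disc, apply (i) with $k_j=2$ to the annuli around the clusters formed by these points at successive scales. For a suitable ordering, the mass of loops passing within $\eps$ of all the points is at most $C\eps^{2n/3}\prod_{j\ge2}\dist(z_j,\{z_1,\dots,z_{j-1}\})^{-2/3}$. Integrate, and use Fatou's lemma.

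In (iv), the loops that reach $|\Re\xi|=\sqrt R$ are covered by (i). The others have $c\sqrt R$ strands in one of $O(\sqrt R)$ fixed annuli, and (ii) applies.
\end{proof}

\section{Reconnection}

\subsection{One loop and two loops}

Let $B'\subset B$ be small concentric discs of ${\mc C}$. If a chord of $B$ meets $\overline{B'}$, the arc between its first and last points in $\overline{B'}$ is called a \emph{passage}. Consider either two disjoint loops with one marked passage each, or one loop with two marked passages. Removing the marked passages leaves a union $E$ of two arcs. We require that both arcs leave $\overline B$, and that both passages lie in the same component $D$ of $B\setminus E$.

The domain $D$ is simply connected and has four marked prime ends. One of their planar pairings, $\alpha$, closes $E$ into two loops. The other, $\beta$, closes it into one loop. We define $\mu^\alpha_D$ and $\mu^\beta_D$ through the same conformal map to $\U$.

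\begin{Lem}\label{env}
There are a universal constant $c_1\in(0,\infty)$ and a measure ${\bf e}(dE)$ such that the marked two-loop measure is ${\bf e}(dE)\mu_D^\alpha$ and the marked one-loop measure is $c_1{\bf e}(dE)\mu_D^\beta$.
\end{Lem}

\begin{proof}
On each arc of $E$, choose a root outside $\overline B$ according to normalized length. Call the roots $y$ and $z$. Seen from a root, each end of $E$ is the $k$-th arrival in $\overline{B'}$ from outside $B$, for some $k$, and this is a stopping time.

For an arc $\eta$, let $\mu_\eta$ be the chordal measure that closes it in its complement. For disjoint arcs $\eta,\eta'$, let $\mu_{\eta,\eta'}$ be the measure on disjoint pairs of curves that join them into one loop. Write $\nu_y(d\eta)$ for the law of the arc explored from $y$ up to given stopping times, and set
\begin{equation}\label{S}
S_{y,z}=\frac{\nu_y(d\eta)}{|\mu_\eta|}\;\frac{\nu_z(d\eta')}{|\mu_{\eta'}|}\;\mu_{\eta,\eta'}.
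\end{equation}
The measure $\nu_y\otimes\nu_z$ is given by the same formula with $\mu_\eta\otimes\mu_{\eta'}$ as last factor. It is therefore enough to prove that
\begin{equation}\label{S2}
S_{y,z}(d\gamma)\,d^2y\,d^2z=c\,\nu(d\gamma)L_\gamma(dy)L_\gamma(dz)
\end{equation}
on the event that the stopped arcs exist and are disjoint. The lemma then follows by restricting the closing curves to $D$ and summing over the four values of $k$.

By (\ref{prop}), increasing the stopping times only restricts (\ref{S}) to the event that the longer arcs exist and are disjoint. So all these measures are restrictions of a single one. Fix $\eta$, and let $\Omega$ be its complement. Given $\eta$, we have a measure $S_{\Omega,z}$ on curves of $\Omega$ that pass through $z$.

This measure is finite and non-zero. To see this, stop $\eta'$ on a small circle about $z$, and use the coordinates that uniformize its complement. Then $|\mu_{\eta'}|$ is bounded below, and the mass of curves crossing the annulus $\Omega\setminus\eta'$ is bounded above, as one sees by lifting them to a strip.

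The measure is also conformally covariant with weight $2/3$ at $z$. Indeed $\nu_z$, restricted to loops in $\Omega$, is covariant, and equals $\nu_z(d\eta')/|\mu_{\eta'}|$ times the chordal measure that closes $\eta'$ in $\Omega$. Hence $|S_{\Omega,z}|=\rho^{-2/3}\varphi(\Theta)$ for some function $\varphi$, where $\rho$ is the conformal radius at $z$.

By (\ref{prop}) again, the law under $S_{\Omega,z}$ of initial and final pieces stopped before $z$ is their chordal SLE law, weighted by the value of $\rho^{-2/3}\varphi(\Theta)$ in the remaining domain. The process $\Theta$ has the same law whether one end grows or both do. Thus $\varphi=e^{2s/3}P_s\varphi$, and Lemma \ref{mix}(i) forces $\varphi=c\sin^2\Theta$. So $|S_{\Omega,z}|$ is a multiple of the chordal Green's function, which is the density of the expected length \cite{LR}.

Now compare $S_{\Omega,z}\,d^2z$ with chordal SLE weighted by $cL(dz)$. By the Markov property, they agree on the $\sigma$-field generated by the dyadic square of a given size containing $z$, and the two ends of the curve stopped at this square. These $\sigma$-fields generate everything as the size tends to $0$. This gives (\ref{S2}).
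\end{proof}

\subsection{The reconnection identity}

Let $v$ be holomorphic on an open set $O\subset{\mc C}$. A \emph{test function} is a function of configurations of the form
$$\Psi(\Sigma)=\ind_{\mc P}(\Sigma)\,H(\Sigma)\,F\Big(\int\varrho\,dL_\Sigma\Big).$$
Here $F$ is $C^1$ with $F,F'$ bounded on $[0,\infty)$, and $\varrho$ is smooth and positive on $O$. The function $H$ is a bounded Hausdorff-Lipschitz function of compact sets. It vanishes unless the set lies in a fixed compact subset of $O$ and has diameter at least a fixed constant. The condition ${\mc P}$ prescribes, for finitely many pairs of points outside $O$, the parity of the number of loops that separate them. These points may include the two ends of ${\mc C}$.

We compare two families:
\begin{itemize}
\item[I.] disjoint pairs $(\gamma_1,\gamma_2)$ of non-contractible loops, with $\gamma_2$ to the right of $\gamma_1$;
\item[II.] loops $\gamma$ of the plane $\C$ that project injectively to ${\mc C}$.
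\end{itemize}
In case II we use a weight $\omega\ge0$ whose sum over the lifts of a loop is $1$ whenever $\Psi\neq0$. It is either a smooth compactly supported function of $\max_\gamma\Im\xi$, or the indicator that $\gamma$ surrounds a given point whose projection is not in $O$.

Let $D_V$ denote the right derivative at $\eps=0$ under $\xi\mapsto\xi+\eps V(\xi)$. Let $D^{(2)}_V$ denote the same derivative when only $\gamma_2$ is moved.

\begin{Prop}\label{recon}
Put $c_0=2\pi c_1$. If the derivatives exist almost everywhere, then
$$\nu\big[\ind_{\rm II}\,D_{-\xi v}(\omega\Psi)\big]=c_0\,\nu^{(2)}\big[\ind_{\rm I}\,D^{(2)}_v\Psi\big].$$
\end{Prop}

\begin{proof}
\emph{Step 1: both sides are contact terms.} In case I, put $\omega=1$ and $g=\dist(\gamma_1,\gamma_2)$, and let $f$ move $\gamma_2$ by $\eps v$. In case II, put $g=\dist(\gamma,\gamma+2\pi i)$, and let $f$ move $\gamma$ by $-\eps\xi v/2\pi$. By Hopf's chord theorem \cite{Hopf}, a planar loop belongs to II exactly when $g>0$. Write $\m$ for the measure in either case.

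In case II, Lemma \ref{arms}(iv) lets us discard the loops that leave $\{|\xi|\le|\log\eps|^3\}$, at a cost smaller than any power of $\eps$. Then $f$ is conformal on a neighbourhood of the region that matters.

Consider a nearby pair of points competing in the definition of $g$. The map $f$ multiplies their difference by $1+O(\eps|\log\eps|^3)$ and adds $\eps a$ to it. In case I, $a=v$, and the moving point is the one on $\gamma_2$. In case II, $a=-iv$, and the moving point is the upper one on $\gamma$.

Take $C_0>2\sup|v|$, the supremum being over a compact neighbourhood of the support. Let $h$ be Lipschitz, equal to $0$ on $[0,C_0]$ and to $1$ on $[2C_0,\infty)$. By conformal invariance, composing $\omega\Psi h(g/\eps)$ with $f$ does not change its integral. Hence, if $D$ is the derivative along $f$,
\begin{equation}\label{cont}
\m[D(\omega\Psi)]=-\lim_{\eps\to0}\eps^{-1}\m[\omega\Psi\,\Xi],\qquad \Xi=h(g\circ f/\eps)-h(g/\eps).
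\end{equation}
Here the difference quotients of $\omega\Psi$ are dominated, by Lemma \ref{arms}(iii) and (iv). We shall compare the two values of $\m[\omega\Psi\,\Xi]$ up to $o(\eps)$.

\emph{Step 2: exceptional configurations.} A \emph{contact} is the projection to ${\mc C}$ of a point in a competing pair at distance at most $10C_0\eps$. If there is no contact, then $\Xi=0$. Four strands run from distance $C\eps$ of a contact to distance $1$. By Lemma \ref{arms}(i), the number $X$ of $\eps$-squares that contain a contact satisfies
$$\m[\omega X]\le C\eps^{x_4-2}=C\eps^{11/12}.$$
Put $q=\eps^{1/10}$, so that $q\eps^{11/12}=o(\eps)$. Call a configuration \emph{bad} in any of the following cases:
\begin{itemize}
\item[(a)] two contacts are more than $q^5$ apart;
\item[(b)] six strands cross the annulus of radii $2q^2$ and $q/2$ about a contact;
\item[(c)] some disc of radius $2q$ carries length more than $q$.
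\end{itemize}
In case (a), every contact has another one at distance at least $q^5/2$. Pairs of contact squares at distance of order $d$ have total mass at most $C\eps^{11/12}(\eps/d)^{11/12}$. If (b) holds and (a) fails, every contact has six strands in a comparable annulus, which costs an additional factor $q^{x_6-x_4}$. Case (c) has mass smaller than any power of $\eps$, by Lemma \ref{arms}(iii). Altogether,
\begin{equation}\label{bad}
\m[\omega X;{\rm bad}]=o(\eps).
\end{equation}

\emph{Step 3: localization.} Let $\varphi$ be a fixed smooth radial probability density, rescaled to have support in $B(0,q^4)$. For two curves $\hat e_1,\hat e_2$ and $a\in\C$, put
$$d^a=\min\big\{|p_2+\eps a-p_1|:\ p_j\in\hat e_j,\ |p_j|\le3q^4\big\},\qquad J^a=\big(h(d^a/\eps)-h(d^0/\eps)\big)\,\varphi(p_1^*).$$
Here $p_1^*$ is a point $p_1$ attaining $d^0$ with least modulus, and $J^a=0$ if there is none. This functional is unchanged when the curves and $a$ are rotated together.

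For $z\in{\mc C}$, take $B'=B(z,q)$ and $B=B(z,2q)$. Consider marked passages $e_1,e_2$ such that $B(z,q^2)\subset D$ and each arc of $E$ goes once around the cylinder. Such a set $E$ is closed by $\alpha$ into a pair of type I, and by $\beta$ into the projection of a loop of type II. Let $e_2$ be the passage on $\gamma_2$ in case I, and the one with the upper lift in case II.

Map $D$ to $\U$, sending $z$ to $0$ with positive derivative. Grow the four ends up to the time $s$ at which the conformal radius at $z$ equals $q^3$. Then $e^{-s}\le q$. Let $\hat e_1,\hat e_2$ be the unexplored curves, mapped to $\U$ and multiplied by $q^3$. Define $J_z=J^{a(z)}(\hat e_1,\hat e_2)$. Put $J_z=0$ if $\sigma\le s$, or if there are no such passages.

By Koebe's theorems, the explored curves stay outside $B(z,q^3/4)$. In particular $\sigma>s$ if both passages reach $B(z,4q^4)$. Moreover, on $B(z,4q^4)$ the map from $e_j$ to $z+\hat e_j$ fixes $z$ and has derivative $1+O(q)$. So $J_z\neq0$ requires a contact within $2q^4$ of $z$, and the two passages are then uniquely determined. It follows that $\int|J_z|\,d^2z\le CX$.

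Now suppose that the configuration is not bad, that $p$ is a contact, and that $|z-p|\le2q^4$. Exactly two passages meet $B(z,q^2)$, and all contacts are between these two passages, within $q^5$ of $p$. Passing to $\hat e_j$ changes the relevant distances by $O(q\eps)$ and the positions by $O(q^5)$. Therefore
$$J_z=\Xi\,\varphi(p-z)+O(q\cdot q^{-8}),\qquad\text{and so}\qquad\int J_z\,d^2z=\Xi+O(q).$$

Reconnection inside $B$ does not affect ${\mc P}$, so $\Psi(E)$ is well defined. It differs from $\Psi(\Sigma)$ by $O(q)$ unless (c) holds. With (\ref{bad}) and Lemma \ref{env}, we obtain
\begin{equation}\label{two}
\m[\omega\Psi\,\Xi]=o(\eps)+\int d^2z\int{\bf e}_z(dE)\,\Psi(E)\times
\begin{cases}\mu^\alpha_D[J_z]&\text{in case I,}\\ c_1\,\mu^\beta_D[J_z]&\text{in case II,}\end{cases}
\end{equation}
where $E$ ranges over the same set in both cases.

\emph{Step 4: the quarter turn.} Orient both loops of the $\alpha$-closure upwards. In counterclockwise order, the four ends are then: $1$, the start of the right passage; $2$, its end; $3$, the end of the left passage; $4$, its start. In case I the moving passage joins $1$ and $2$.

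In case II the passages join $2,3$ and $4,1$. The arcs of $E$ run upwards from $2,3$ to $1,4$, so the moving passage is the one that joins $4$ and $1$. Put
$$k(\theta)=\Delta(\theta)^{-1}\mu_\theta^{\alpha}\big[J^{v(z)}\big],\qquad R\theta=\Big(\theta_4-\frac{3\pi}2,\ \theta_1+\frac\pi2,\ \theta_2+\frac\pi2,\ \theta_3+\frac\pi2\Big).$$
The map $R$ is a cyclic relabelling followed by a rotation through $\pi/2$, and this rotation turns $-iv(z)$ into $v(z)$. Also, $R$ preserves $\Delta$ and commutes with the Dyson dynamics. So (\ref{girs}) gives
$$\mu^\alpha_D[J_z]=e^{-x_4s}\Delta(\theta)\,\E_\theta[k(\theta(s))],\qquad \mu^\beta_D[J_z]=e^{-x_4s}\Delta(\theta)\,\E_{R\theta}[k(\theta(s))].$$
The starting points $\theta$ and $R\theta$ have the same mean. By Lemma \ref{mix}(i), the two laws of $\theta(s)$ have relative density $1+O(q)$. Hence
$$\big|\mu^\alpha_D[J_z]-\mu^\beta_D[J_z]\big|\le Cq\,\mu_D^\alpha[|J_z|].$$
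In (\ref{two}) this error integrates to $O(q\eps^{11/12})=o(\eps)$. We conclude by (\ref{cont}).
\end{proof}

\section{Local expansions}

In this section we use the coordinate $u=(w-1)/(w+1)$, so that $\xi=\log\frac{1+u}{1-u}$. The ends of the cylinder are $u=\pm1$, and the root $w=1$ is $u=0$. Loops are oriented, and each orientation is given the mass of the unoriented loop. Let ${\mc N}^+$ be the set of loops with $-1$ on their left and $1$ on their right.

Fix $t>0$. We consider three functionals $\Phi$, each with an exponent $d$:
$$\Phi=\ind_{{\mc N}^+}e^{-t\ell}\ \text{ or }\ \ind_{{\mc N}^+}\ell e^{-t\ell},\quad d=2;\qquad\qquad\Phi=1-\ind_{{\mc N}^c}e^{-t\ell},\quad d=\frac43.$$
They also make sense for a curve with both endpoints near $0$; its homotopy class is found by closing it with a segment. In this section and the next, $\eps>0$ is an arbitrarily small exponent.

\subsection{SLE outside a small set}

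Let $K\ni0$ be compact and connected, with connected complement and small radius $\rho=\max_K|u|$. Mark two prime ends. Map $\U$ onto the complement of $K$ by $z\mapsto\capa(K)/z+b+O(\rho z)$, and let $\theta(K)$ be the angles of the marked points.

The preimages of $\pm1$ are $(\pm1+b)\capa(K)+O(\rho^3)$. An automorphism of $\U$ within $O(\rho^2)$ of the identity takes them to $\pm r$. In this symmetric normalization, the parameters are
\begin{equation}\label{par}
r=\capa(K)(1+O(\rho^2)),\qquad\theta=\theta(K)+O(\rho^2).
\end{equation}
Composing with $z=r/u$ gives a conformal map $\phi$ from $\{|u|>r\}$ onto the complement of $K$ that fixes $\pm1$.

The function $\xi\circ\ph\!-\xi$ is holomorphic on $\{|u|\ge2r\}$, including at $\pm1$ and $\infty$, and it is $O(\rho)$ on the boundary of this region. So for $|u|\ge4r$, the derivative of $\phi$ in the metric of the cylinder is $1+O(\rho^2/(|u|\wedge1)^2)$.

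Suppose that $\gamma$ consists of a part in $K$ and a curve $\phi(\tilde\gamma)$. Suppose also that $\gamma$ and $\tilde\gamma$ have length at most $As^{4/3}$ in each disc $B(0,s)$ with $\rho\le s\le1/2$, where $A\ge1$. Summing over dyadic scales gives
\begin{equation}\label{comp}
|\Phi(\gamma)-\Phi(\tilde\gamma)|\le CA\rho^{4/3}.
\end{equation}
When $d=2$, the left side vanishes unless $\tilde\gamma\in{\mc N}$.

Let $\tilde\gamma$ be a chordal SLE in $\{|u|>r\}$. By \cite{RZ} and Koebe's theorem, its $n$-point Green's function is at most
$$C_n\prod_j\dist\big(u_j,\{|u|=r\}\cup\{u_1,\dots,u_{j-1}\}\big)^{-2/3}.$$
So the $n$-th moment of its length in $B(0,s)$ is at most $C_ns^{4n/3}$. The one-point estimate at $\infty$ shows that $\tilde\gamma\in{\mc N}$ has probability at most $Cr^{2/3}$. These bounds are uniform in the endpoints. Let $\psi(r,\theta)$ be the expectation of $\Phi(\tilde\gamma)$.

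\begin{Lem}\label{disc}
There are constants $b_{-1},b_0,b_1$, depending on $\Phi$, such that uniformly in $\theta$,
$$\psi(r,\theta)=\sum_{p=-1}^1b_p\,r^{(2+|p|)/3}G_p(\theta)+O(r^{d-\eps}).$$
\end{Lem}

\begin{proof}
Grow both ends, keeping the symmetric normalization. The Loewner vector field $z(e^{i\theta}+z)/(e^{i\theta}-z)$ takes the values $\pm r+2r^2e^{-i\theta}+O(r^3)$ at $\pm r$. So the normalization is maintained by adding an infinitesimal automorphism of size $O(r^2)$. Growth at $e^{i\theta}$ increases $\log r$ at a rate $1+a(r,\theta)$, where $a$ is smooth and $O(r^2)$.

Define new coordinates $\tau(r)=\log r+O(r^2)$ and $\vartheta(r,\theta)=\theta+O(r^2)$ by
$$(\partial_\theta\vartheta)^2=r\tau'(r)(1+a),$$
where $\tau'$ is fixed by requiring that $\vartheta$ increase by $2\pi$ around the circle. Grow each end at rate $\frac12(\partial_\theta\vartheta)^{-2}$. Then $\tau$ increases at unit speed, and $\vartheta_1,\vartheta_2$ are driven by independent Brownian motions of variance exactly $\kappa/2$ per unit time. The poles of their drifts at $\vartheta_1=\vartheta_2$ are the same as for $P_s$, so the drifts differ from those of $P_s$ by a uniform $O(r^2)$. By Girsanov's theorem, over a bounded time interval the two killed processes are within $O(r^2)$ in total variation.

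Write $\psi_\tau$ for $\psi$ as a function of $\vartheta$. Apply (\ref{comp}) with $A=r^{-\eps}$ to the union of the disc and the curves explored up to time $s\le1$. The length bounds fail with probability smaller than any power of $r$. If the curve is completed before time $s$, then $\Phi$ is $0$ when $d=2$, and is $O(r^{4/3-\eps})$ otherwise. Hence
$$\psi_\tau=P_s\psi_{\tau+s}+O(e^{(d-\eps)\tau}),\qquad0\le s\le1.$$

Since $d-\eps>1$, it follows that $e^{-(2+|p|)\tau/3}\Pi_p\psi_\tau$ converges as $\tau\to-\infty$, and that
$$\Pi_p\psi_\tau=b_pe^{(2+|p|)\tau/3}G_p+O(e^{(d-\eps)\tau}).$$
For the remaining component of $\psi_\tau$, iterate the recursion up to a fixed value of $\tau$. Lemma \ref{mix}(ii) bounds this component by
$$Ce^{2\tau}+C\sum_{n\ge0}e^{-2n}e^{(d-\eps)(\tau+n)}=O(e^{(d-\eps)\tau}).$$
Returning to the coordinates $(r,\theta)$ costs $O(r^2)$.
\end{proof}

\subsection{Local functionals of loops}

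Put $B_k=B(0,2^k)$. Let $\m$ be one of two finite measures. The first is $\nu$ on loops $\gamma$ that meet $B_1$ and have diameter at least $1/2$. The second is $\nu^{(2)}$ on pairs $(\gamma_1,\gamma)$ of such loops with $\diam\gamma_1\le\diam\gamma$.

For one loop, put $j=1$. For two loops, let $j\ge1$ be minimal with $\gamma_1\subset B_j$. Let $k>j$ be minimal such that either $\gamma\subset B_k$, or $\gamma\cap\overline{B_j}$ lies in a single chord $\eta$ of $B_k$. In the latter case we call $(\gamma_1,k,\eta)$ the \emph{core}, omitting $\gamma_1$ if there is only one loop.

A function $Q$ is \emph{local} if it has all moments under $\m$, and depends only on the core whenever the core exists.

\begin{Prop}\label{ope}
If $Q$ is local, then as $\delta\to0$,
$$\m[Q\,\Phi(\delta\gamma)]=a(Q)\,\nu_1[\Phi]\,\delta^{2/3}+a'(Q,\Phi)\,\delta+O(\delta^{d-\eps}).$$
The constant $a(Q)$ does not depend on $\Phi$ or $t$. It is positive if $Q\ge0$ and $Q>0$ on a set of cores of positive mass.
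\end{Prop}

\begin{proof}
By the minimality of $j$ and $k$, there are four strands from radius $4$ to $2^{j-3}$, and four from radius $2^j$ to $2^{k-1}$. By Lemma \ref{arms}(i), each value of $(j,k)$ has mass at most $C2^{-x_4k}$. H\"older's inequality shows that the configurations with a given $k$ contribute at most $C2^{-5k/2}$ to $\m[|Q|]$.

Put $\rho=2^k\delta$. The values of $k$ for which $\rho$ exceeds a small constant contribute $O(\delta^{5/2})$. By Lemma \ref{arms}(iii), we may assume the length bounds of (\ref{comp}) with $A=\delta^{-\eps}$. A loop without a core then has $\Phi(\delta\gamma)=O(\delta^{-\eps}\rho^d)$.

Given the core, the only condition on the rest of $\gamma$ is that it avoid $\overline{B_j}$ (and, for two loops, that $\diam\gamma\ge\diam\gamma_1$). The condition on diameters is automatic when $k\ge j+2$. When $k=j+1$ we drop it. This adds configurations with $\gamma\subset B_{j+2}$, which obey the same two bounds as those without a core. To keep the bound on $|Q|$ for them, note that given any core with $k=j+1$, we may equally restrict to those continuations that leave $B_{j+2}$; these have a probability at least $c\sin^2\Theta$, and the functionals used below are bounded in the two-loop case. Accordingly, for two loops we include boundedness of $Q$ in the definition of locality.

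By (M) and restriction, the rest of $\gamma$ is now a chordal SLE outside the filling $K$ of $\eta\cup\overline{B_j}$. By (\ref{par}), (\ref{comp}) and Lemma \ref{disc}, we may replace $\Phi(\delta\gamma)$ by
$$\sum_{p=-1}^1b_p\,(\delta\capa K)^{(2+|p|)/3}\,G_p(\theta(K))+O(\delta^{-\eps}\rho^{d}).$$
Since $d<5/2$, the sums over $k$ converge. This gives the expansion, with first coefficient
$$b_0\,\m[Q\,(\capa K)^{2/3}\sin^2\Theta(K)].$$

To identify $b_0$, take one loop and $Q=L_\gamma(\U)$. Then $\m[Q\Phi(\delta\gamma)]$ is $\delta^{-4/3}$ times the integral, over roots in $B(0,\delta)$, of the rooted expectation of $\Phi\ind_{\diam\ge\delta/2}$. As $\Phi$ is invariant under translations of the cylinder, this is asymptotic to $c\,\delta^{2/3}\nu_1[\Phi]$. So $b_0$ is a universal positive multiple of $\nu_1[\Phi]$.
\end{proof}

For $d=2$ the expansion has no term of order $\delta^{5/3}$. This is what will allow us to divide by $\delta$ and still read off the coefficient of $\delta^{2/3}$.

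\section{Differential equations}

\begin{Prop}\label{sys}
For all $t>0$,
\begin{align}
2tT'&=T-ZN,\label{eT}\\
2tN'&=N-ZT.\label{eN}
\end{align}
\end{Prop}

The first equation describes a contractible loop that touches itself around the cylinder and splits into two non-contractible loops. The second describes a non-contractible loop that pinches off a contractible one.

Fix smooth cut-offs $h$ and $\chi$ with values in $[0,1]$. We take $h=0$ on $[0,1/4]$ and $h=1$ on $[1/2,\infty)$, while $\chi=1$ on $(-\infty,0]$ and $\chi=0$ on $[1,\infty)$. The test functions below are built from lengths, maxima and minima, so their right derivatives exist.

\subsection{Contractible loops}

Let $\varphi$ be smooth and compactly supported, with integral $1$. Apply Proposition \ref{recon} with $v=1$, with $\omega$ a function of $Y=\max\Im\xi$, and with
$$\Psi=\ell e^{-t\ell}\;h(\diam\Sigma/\delta)\;\varphi(X)\;\chi(-\min\Re\xi-\Lambda),\qquad X=\max\Re\xi.$$
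We let $\Lambda\to\infty$, and then $\delta\to0$. Loops of width more than $\Lambda/4$ contribute nothing in the limit, by Lemma \ref{arms}(iv).

On the right side, $h=1$, and moving $\gamma_2$ only replaces $\varphi$ by $\varphi'$. For two fixed shapes, the integral of $\ind_{\rm I}\chi$ over the position of $\gamma_1$ is $X+\Lambda$ plus a constant. Since $\int\varphi'=0$ and $\int X\varphi'=-1$, the right side tends to
$$-c_0\lambda^2\,{\bf E}\otimes{\bf E}\big[(\ell_1+\ell_2)e^{-t(\ell_1+\ell_2)}\big]=2c_0\lambda^2ZZ'=-4\pi c_0\lambda\,ZN.$$

On the left side, the field $-\xi$ is a dilation. It changes $X$, $Y$ and the diameter of a small loop at relative rate $-1$, and $\ell$ at relative rate $-4/3$. The variables $(X,Y)$ are distributed according to Lebesgue measure, and
$$\iint(-X\partial_X-Y\partial_Y)(\varphi\omega)=2\iint\varphi\omega=4\pi.$$
The factor $\ell$ converts the measure per unit area into the rooted measure. So as $\Lambda\to\infty$ the left side tends to
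$$2\pi\,\nu_1\Big[\ind_{{\mc N}^c}e^{-t\ell}\Big(\big(\tfrac23+\tfrac43t\ell\big)h(s)-sh'(s)\Big)\Big],\qquad s=\diam\gamma/\delta.$$

If the diameter were measured in the $w$-plane, $\nu_1[\frac23h(s)-sh'(s)]$ would vanish, because $s$ would have density proportional to $s^{-5/3}$. For loops of size $O(\delta)$ the two diameters differ by a factor $1+O(\delta)$. So this integral is $O(\delta^{1/3})$. Subtract it and let $\delta\to0$. Dominated convergence gives
$$\frac43tT'-\frac23T=-2c_0\lambda\,ZN.$$
Letting $t\to0$ and using (\ref{NZ}) shows that $c_0\lambda=1/3$. This proves (\ref{eT}).

\subsection{Non-contractible loops}

We return to the coordinate $u$, in which $\partial_\xi=\frac12(1-u^2)\partial_u$. Let ${\mc P}$ be the condition that the alternating two-colouring of the complement of $\Sigma$ gives one colour to $-1,-\delta$ and the other to $\delta,1$. Put
$$M(\Sigma)=h\Big(\frac{\dist(-\delta,\Sigma)}\delta\Big)h\Big(\frac{\dist(\delta,\Sigma)}\delta\Big),\qquad\Psi=\ind_{\mc P}\,M\,e^{-t\ell}\,\chi\big(\max_\Sigma|\Re\xi|-\Lambda\big).$$
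We apply Proposition \ref{recon} on two auxiliary cylinders, with coordinates
$$\xi_-=\log\frac{\delta+u}{1+u},\qquad\xi_+=\log\frac{\delta-u}{1-u}.$$
On the first we use the field $-\partial_\xi$, and $\omega$ selects the lift that surrounds the real value of $\xi_-(\delta)$. On the second we use the field $\partial_\xi$ and the real value of $\xi_+(-\delta)$. In both cases $O$ is the complement of the four marked points.

On the first cylinder, a pair of type I satisfies ${\mc P}$ when $\gamma_1$ separates $-\delta$ from the other three marked points and $\gamma_2$ separates $-1$ from the other three. The field moves $\gamma_2$ towards $-1$. The second cylinder is the mirror image.

Add the two identities and let $\Lambda\to\infty$, using Lemma \ref{arms}(iv). The points of $\Sigma$ nearest to $\pm\delta$ are almost everywhere unique, by translation invariance, so the derivative of $M$ is linear in the field. We obtain
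\begin{equation}\label{key}
\nu\big[\ind_{\mc P}D_V(Me^{-t\ell})\big]=c_0(I_1+I_2),\qquad V=\Big(\log\frac{\delta+u}{\delta-u}-\xi\Big)\partial_\xi.
\end{equation}
Here $I_1$ comes from the derivative of $\chi$, and $I_2$ from that of $M$; moving $\gamma_2$ does not change $\ell$. We expand each term up to $o(\delta^{2/3})$. Below, constants denoted by $A$ may depend on $t$, while those denoted by $a_j$ do not.

\emph{The term $I_1$.} Here $\gamma_2$ is far away along the cylinder, and $\int\chi'=-1$. Let ${\mc S}$ be the set of loops that separate $-\delta$ from $\delta$. Then
$$I_1=-\lambda Z(t)\,\nu\big[M\ind_{\mc S}\ind_{{\mc N}^c}e^{-t\ell}\big].$$
By scale invariance, $\nu[M\ind_{\mc S}]$ is a finite constant. Apply Proposition \ref{ope} with $\Phi=1-\ind_{{\mc N}^c}e^{-t\ell}$. It gives
$$I_1=A+a_1ZT\,\delta^{2/3}+o(\delta^{2/3}).$$

\emph{The term $I_2$.} Both loops now meet $B(0,2\delta)$, and $\gamma_2\in{\mc N}$. The derivative of $M$ is $O(1/\delta)$. By Lemma \ref{arms}(i), the pairs in which $\gamma_1$ has diameter of order $\rho\le1$ have mass at most $C(\delta/\rho)^{x_4}\rho^{2/3}$. Those with $\diam\gamma_1\ge1/2$ have mass $O(\delta^{x_4})$ and can be ignored. Replacing $e^{-t\ell(\gamma_1)}$ by $1$ costs at most
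$$C\delta^{-1-\eps}\sum_{\rho\ {\rm dyadic}}(\delta/\rho)^{x_4}\rho^{2/3}\rho^{4/3}=O(\delta^{1-\eps}).$$
Replacing $\partial_\xi$ by $\frac12\partial_u$ changes the derivative of $M$ by $O(\delta)$.

Orient $\gamma_2$ so that it lies in ${\mc N}^+$. The remaining topological conditions only specify which of $\pm\delta$ is inside $\gamma_1$, and on which side of $\gamma_2$ both points lie. After rescaling by $1/\delta$, they depend only on the core. So $I_2=\delta^{-1}\m[Q\,\Phi(\delta\gamma)]+o(\delta^{2/3})$, where $\Phi=\ind_{{\mc N}^+}e^{-t\ell}$ and $Q$ is a bounded local function that does not depend on $\delta$. Proposition \ref{ope}, with $d=2$, gives
$$I_2=A\delta^{-1/3}+A'+o(\delta^{2/3}).$$

\emph{The derivative of $\ell$.} Differentiating the coefficient of $V$ with respect to $\xi$ gives
$$D_V\ell=-\frac43\ell+\frac43\,\Re\int\frac{\delta(1-u^2)}{\delta^2-u^2}\,d\ell.$$
When $M\ne0$, the integrand is $O(\delta+\delta(|u|\vee\delta)^{-2})$. By Lemma \ref{arms}(iii), the integral is then $O(\delta^{1/3-\eps}+\delta\ell)$, outside a set of mass smaller than any power of $\delta$. Also $\nu[{\mc P}]\le C\delta^{2/3}$. So this part of the left side of (\ref{key}) equals
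$$\frac43t\,\nu\big[\ind_{\mc P}M\ell e^{-t\ell}\big]+o(\delta^{2/3})=-a_2\,tN'\,\delta^{2/3}+o(\delta^{2/3}).$$
The local function used here is the rescaled $M$, times the indicator that $-1$ is on the left of the loop and $1$ on its right. A positive mass of chords of $B_2$ run close to the vertical diameter, and by (M) the rest of the loop avoids $\overline{B_1}$ with positive probability. Hence $a_2>0$.

\emph{The derivative of $M$.} Suppose that the rescaled loop has a core with $2^k\delta<1/2$. On $\gamma\cap B(0,2\delta)$, the branches of $\xi_\pm$ are then obtained by following the segment $[-\delta,\delta]$ to the loop, and continuing along the chord $\delta\eta$. Along these paths $\log(1\pm u)$ keep their principal values. So at the points where it acts on $M$,
$$V=\big(\tfrac12W-u+O(\delta^2(1+|W|))\big)\,\partial_u,$$
where $W$ is a branch of $\log\frac{\delta+u}{\delta-u}$ that depends only on the rescaled core.

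By Lemma \ref{arms}(iv), $W$ and the actual branch of $\xi_--\xi_+$ have all moments, uniformly in $\delta$. The loops without such a core have mass $O(\delta^{x_4})$, so they can be ignored. Thus we may replace $D_VM$ by $\delta^{-1}Q_1+Q_2$, where $Q_1$ and $Q_2$ are fixed local functions of the rescaled loop. Proposition \ref{ope} gives the contribution
$$A\delta^{-1/3}+A'+a_3N\,\delta^{2/3}+o(\delta^{2/3}).$$

\emph{Conclusion.} Equating the coefficients of $\delta^{2/3}$ in (\ref{key}) gives
$$a_2\,tN'=a_3N-c_0a_1ZT.$$
Letting $t\to0$ shows that $a_3=c_0a_1$. So $tN'=b(N-ZT)$ for a constant $b$.

Divide this equation and (\ref{eT}) by $t$, and let $t\to0$. From (\ref{eT}) we get $T'(0)+Z'(0)N(0)=-N'(0)$. Therefore
$$N'(0)=b\big(N'(0)-T'(0)-Z'(0)N(0)\big)=2bN'(0).$$
Since $N'(0)<0$, we have $b=1/2$. This proves (\ref{eN}), and completes the proof of Proposition \ref{sys}. \qed

\section{Explicit solution}

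Problem (\ref{P3}) has at most one real solution. Indeed, as a function of $\log r$, the difference $y$ of two solutions satisfies $y''=qy$ with $q>0$, and $y'\to0$ at both ends. If $y>0$ at some point, then $|y'|$ increases in one of the two directions from that point, which is impossible. The same applies to $-y$.

A solution was constructed by McCoy, Tracy and Wu \cite{MTW}; see \cite{TW1} for the determinantal form. Let $K_r$ be the operator on $L^2(0,\infty)$ with kernel
$$K_r(x,y)=\frac1{2\pi}\,\frac{\exp\big(-\frac r4(x+x^{-1}+y+y^{-1})\big)}{x+y}.$$
Then $U(r)=\log\det(1+K_r)-\log\det(1-K_r)$ is a positive solution of the differential equation in (\ref{P3}), and
\begin{equation}\label{conn}
e^{-U(r)}\sim\frac{\sf g}2\,r^{1/3}\quad(r\to0),\qquad U(r)\sim\frac{e^{-r}}{\sqrt{2\pi r}}\quad(r\to\infty).
\end{equation}
This is the case $\sigma=1/3$ of their connection formula. Since $U$ is convex in $\log r$, the boundary conditions in (\ref{P3}) follow.

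\begin{thm}\label{main}
Let $t,r>0$ be related by
$$t\,{\bf E}\ell=\left(\frac{3\,\Gamma(2/3)}{2\,\Gamma(1/3)}\right)^2r^{4/3}.$$
Then the non-contractible loops satisfy
$${\bf E}[e^{-t\ell}]=-3rU'(r)=3r\frac{d}{dr}\log\frac{\det(1-K_r)}{\det(1+K_r)}.$$
The rooted partition functions of contractible and non-contractible loops are given by
$$\frac{T(t)}{T(0)}=\frac{{\sf g}^2}2\,r^{2/3}\cosh2U(r),\qquad\frac{N(t)}{N(0)}=\frac{{\sf g}^2}2\,r^{2/3}\sinh2U(r).$$
\end{thm}

\begin{proof}
For $t>0$ we have $T-N=\nu_1[1-e^{-t\ell}]>0$. By Proposition \ref{sys},
\begin{equation}\label{pm}
2t\,\frac d{dt}\log(T\pm N)=1\mp Z.
\end{equation}
Adding the two equations gives $T^2-N^2=b^2t$ for a constant $b>0$. So we can write
$$T=b\sqrt t\cosh2U,\qquad N=b\sqrt t\sinh2U$$
for some function $U$. Subtracting the two equations gives $4t\,dU/dt=-Z$.

Define $r$ by $r^2=16\pi b\,t^{3/2}/(9\lambda)$. Then $r\partial_r=\frac43t\partial_t$, and $r\partial_rU=-Z/3$. By (\ref{NZ}),
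$$(r\partial_r)^2U=-\frac49tZ'=\frac{8\pi}{9\lambda}\,tN=\frac{r^2}2\sinh2U.$$
As $Z(0)=1$ and $Z(\infty)=0$, the function $U$ is the solution of (\ref{P3}).

It remains to fix the constants. Insert the first asymptotic of (\ref{conn}) into the differential equation and integrate. This gives
$$Z=1-\frac9{4{\sf g}^2}\,r^{4/3}+o(r^{4/3}).$$
Comparing with $Z=1-t\,{\bf E}\ell+o(t)$ gives the stated relation between $t$ and $r$. Finally, letting $t\to0$ in the formula for $N$ gives $b\sqrt t=\frac12N(0)\,{\sf g}^2r^{2/3}$.
\end{proof}

\begin{Cor}
Under ${\bf P}$,
$$\frac{{\bf E}[\ell^2]}{({\bf E}\ell)^2}=\frac{{\sf g}^6}{36}-\frac12=1.1654\dots,\qquad\lim_{x\to0}x^3\log{\bf P}[\ell\le x\,{\bf E}\ell]=-\frac{{\sf g}^6}{108}.$$
\end{Cor}

\begin{proof}
Put $s=t\,{\bf E}\ell$. By (\ref{pm}), $T+N=2N(0)(1+s/2+o(s))$. By (\ref{conn}),
$$\frac{T-N}{T+N}=e^{-4U}\sim\frac{{\sf g}^6}{36}\,s.$$
Hence $-dZ/ds=N/N(0)=1-({\sf g}^6/36-1/2)s+o(s)$, which is the first formula.

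As $r\to\infty$, integrating the differential equation and using (\ref{conn}) gives $\log Z\sim-r=-(4{\sf g}^2s/9)^{3/4}$. The second formula follows from de Bruijn's Tauberian theorem.
\end{proof}

The constants can be compared with an earlier computation at the critical point. The two-point formula of Section 2.1 gives
$$(T-N)'(0)=c_*\int|w|^{-4/3}|1-w|^{-4/3}\,d^2w=\pi c_*{\sf g}^3.$$
With the asymptotics of $(T-N)/(T+N)$ above, this yields $N(0)^2=9\lambda c_*/{\sf g}^3$. For the Brownian normalization $\lambda=1/5$, this agrees with the three-point structure constant of the edge field of the Brownian loop soup, obtained by other means in \cite{CFGK}.

The restriction property enters through Lemmas \ref{arms} and \ref{env}, and through the conformal invariance used in (\ref{cont}). The quarter turn itself holds for the Dyson process at any $\kappa\le4$. It would be interesting to know what it implies for conformal loop ensembles, where all the loops would have to be weighted by their lengths.

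\begin{thebibliography}{99}\small

\bibitem{AB} M. Aizenman and A. Burchard. H\"older regularity and dimension bounds for random curves. \emph{Duke Math. J.} 99, 1999.

\bibitem{ADA} M. Aizenman, B. Duplantier and A. Aharony. Path-crossing exponents and the external perimeter in 2D percolation. \emph{Phys. Rev. Lett.} 83, 1999.

\bibitem{CFGK} F. Camia, V. Foit, A. Gandolfi and M. Kleban. Scalar conformal primary fields in the Brownian loop soup. \emph{Comm. Math. Phys.} 400, 2023.

\bibitem{CN} F. Camia and C. Newman. Two-dimensional critical percolation: the full scaling limit. \emph{Comm. Math. Phys.} 268, 2006.

\bibitem{Ca} J. Cardy. Stochastic Loewner evolution and Dyson's circular ensembles. \emph{J. Phys. A} 36, 2003.

\bibitem{CV} S. Cecotti and C. Vafa. Topological--anti-topological fusion. \emph{Nucl. Phys. B} 367, 1991.

\bibitem{CHW} M. Chen, C. Huang and H. Wu. Classification of commutation relation for multi-chordal SLE. arXiv:2610.04362.

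\bibitem{DGLZ} H. Du, Y. Gao, X. Li and Z. Zhuang. Sharp asymptotics for arm probabilities in critical planar percolation. \emph{Comm. Math. Phys.} 405, 2024.

\bibitem{Dub} J. Dub\'edat. Euler integrals for commuting SLEs. \emph{J. Stat. Phys.} 123, 2006.

\bibitem{DCS} H. Duminil-Copin and S. Smirnov. The connective constant of the honeycomb lattice equals $\sqrt{2+\sqrt2}$. \emph{Ann. of Math.} 175, 2012.

\bibitem{FS} P. Fendley and H. Saleur. $N=2$ supersymmetry, Painlev\'e III and exact scaling functions in 2D polymers. \emph{Nucl. Phys. B} 388, 1992.

\bibitem{FLPW} Y. Feng, M. Liu, E. Peltola and H. Wu. Multiple SLEs for $\kappa\in(0,8)$: Coulomb gas integrals and pure partition functions. arXiv:2406.06522.

\bibitem{FK} S. Flores and P. Kleban. A solution space for a system of null-state partial differential equations, Parts 1--4. \emph{Comm. Math. Phys.} 333, 2015.

\bibitem{GMQ} E. Gwynne, J. Miller and W. Qian. Conformal invariance of CLE$_\kappa$ on the Riemann sphere for $\kappa\in(4,8)$. \emph{Int. Math. Res. Not.}, 2021.

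\bibitem{HL} V. Healey and G. Lawler. $N$-sided radial Schramm-Loewner evolution. \emph{Probab. Theory Related Fields} 181, 2021.

\bibitem{HY} N. Holden and Y. Yuan. Regularity of the Schramm-Loewner evolution: up-to-constant variation and modulus of continuity. arXiv preprint, 2022.

\bibitem{Hopf} H. Hopf. \"Uber die Sehnen ebener Kontinuen und die Schleifen geschlossener Wege. \emph{Comment. Math. Helv.} 9, 1937.

\bibitem{HWY} C. Huang, H. Wu and L. Yang. Multiple SLEs and Dyson Brownian motion: transition density and Green's function. arXiv:2311.06789.

\bibitem{KP} K. Kyt\"ol\"a and E. Peltola. Pure partition functions of multiple SLEs. \emph{Comm. Math. Phys.} 346, 2016.

\bibitem{Law} G. Lawler. Partition functions, loop measure, and versions of SLE. \emph{J. Stat. Phys.} 134, 2009.

\bibitem{LR} G. Lawler and M. Rezaei. Minkowski content and natural parameterization for the Schramm-Loewner evolution. \emph{Ann. Probab.} 43, 2015.

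\bibitem{LSW} G. Lawler, O. Schramm and W. Werner. Conformal restriction: the chordal case. \emph{J. Amer. Math. Soc.} 16, 2003.

\bibitem{MS} N. Makarov and S. Smirnov. Off-critical lattice models and massive SLEs. In \emph{XVIth International Congress on Mathematical Physics}, 2010.

\bibitem{MTW} B. McCoy, C. Tracy and T. T. Wu. Painlev\'e functions of the third kind. \emph{J. Math. Phys.} 18, 1977.

\bibitem{No} P. Nolin. Near-critical percolation in two dimensions. \emph{Electron. J. Probab.} 13, 2008.

\bibitem{RZ} M. Rezaei and D. Zhan. Higher moments of the natural parameterization for SLE curves. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 53, 2017.

\bibitem{Sal} H. Saleur. Polymers and percolation in two dimensions and twisted $N=2$ supersymmetry. \emph{Nucl. Phys. B} 382, 1992.

\bibitem{SW} S. Smirnov and W. Werner. Critical exponents for two-dimensional percolation. \emph{Math. Res. Lett.} 8, 2001.

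\bibitem{TW1} C. Tracy and H. Widom. Fredholm determinants and the mKdV/sinh-Gordon hierarchies. \emph{Comm. Math. Phys.} 179, 1996.

\bibitem{TW2} C. Tracy and H. Widom. Proofs of two conjectures related to the thermodynamic Bethe ansatz. \emph{Comm. Math. Phys.} 179, 1996.

\bibitem{Wang} F.-Y. Wang. Logarithmic Sobolev inequalities on noncompact Riemannian manifolds. \emph{Probab. Theory Related Fields} 109, 1997.

\bibitem{W} W. Werner. The conformally invariant measure on self-avoiding loops. \emph{J. Amer. Math. Soc.} 21, 2008.

\bibitem{Zam} Al. B. Zamolodchikov. Painlev\'e III and 2D polymers. \emph{Nucl. Phys. B} 432, 1994.

\bibitem{Zh} D. Zhan. SLE loop measures. \emph{Probab. Theory Related Fields} 179, 2021.

\end{thebibliography}

\end{document}
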